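\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]

\begin{document}
\title{Semiclassical limit and motion of traveling waves for the one-dimensional Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the semiclassical limit of the one-dimensional Gross-Pitaevskii equation for all times and for arbitrary data of bounded energy, on the line and on the circle. The limit depends only on the local Lyapunov exponent of the Zakharov-Shabat system at time zero, and on the line it is given by an explicit concave maximization problem. We deduce the trajectory of a dark soliton under perturbations which are neither localized nor small in energy.
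\end{abstract}

\section{Introduction}

The one-dimensional Gross-Pitaevskii equation
\begin{equation}\label{GP}
iq_t+q_{xx}=2(|q|^2-1)q
\end{equation}
is the standard model for an elongated Bose-Einstein condensate. It conserves the Ginzburg-Landau energy $\int |q_x|^2+(|q|^2-1)^2\,dx$. Up to symmetries, its nonconstant traveling waves of finite energy are the dark solitons $U_c(x-ct)$, where
\[
U_c(x)=\kappa\tanh(\kappa x)+\frac{ic}2,\qquad \kappa=\sqrt{1-c^2/4},\quad |c|<2 .
\]
Their orbital stability is due to Lin \cite{Lin} for $c\ne0$, and to B\'ethuel, Gravejat, Saut and Smets \cite{BGSS} and G\'erard and Zhang \cite{GZ} for $c=0$. The result of \cite{GZ}, obtained by inverse scattering, also locates the wave: a small, smooth and decaying perturbation of $U_0$ stays close to $U_0(x-\beta t)$, where $\beta$ is proportional to an eigenvalue of the Lax operator. Asymptotic stability in the energy space was proved in \cite{BGS,GS}, see also \cite{HM}, and large decaying perturbations were treated in \cite{CJ}.

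In all these results the soliton ends up moving through a condensate at rest. We are interested in perturbations which keep acting on it, such as long waves of large amplitude, noise, or a gas of other solitons. These carry an energy of order $1/\ep$ over a length of order $1/\ep$, and they act on times of the same order. We therefore set $u^\ep(t,x)=q(t/\ep,x/\ep)$, which gives
\begin{equation}\label{SGP}
i\ep u^\ep_t+\ep^2u^\ep_{xx}=2(|u^\ep|^2-1)u^\ep,\qquad u^\ep(0)=u_0^\ep ,
\end{equation}
and we let $\ep\in(0,1]$ run through a sequence tending to $0$. The densities of mass, momentum and energy are
\[
n^\ep=|u^\ep|^2,\qquad j^\ep=\ep\Im(\overline{u^\ep}u^\ep_x),\qquad e^\ep=\ep^2|u^\ep_x|^2+(|u^\ep|^2-1)^2 .
\]
We always assume that one of the following holds, with $E$ independent of $\ep$:
\begin{itemize}
\item[(L)] $\int_\R e^\ep(0,x)\,dx\le E$;
\item[(P)] $u_0^\ep\in H^1_{\rm loc}(\R)$ is $1$-periodic and $\int_0^1 e^\ep(0,x)\,dx\le E$.
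\end{itemize}

Before following a soliton, one has to know how the background moves, that is, to find the limits of $n^\ep$ and $j^\ep$. This is the problem of the semiclassical limit. For smooth data $u_0^\ep=ae^{iS/\ep}$, the limit solves the compressible Euler equations until their solution breaks (G\'erard \cite{G93}, Grenier \cite{Gr}). Dispersive shocks appear afterwards. Their weak limit was computed for the KdV equation by Lax and Levermore \cite{LL} and Venakides \cite{V}, and for (\ref{SGP}) by Jin, Levermore and McLaughlin \cite{JLM}. These works assume that the data have a special shape, and they replace the true spectral data by WKB approximations, which changes the solution. Riemann-Hilbert methods give finer information for particular analytic or explicit data \cite{DVZ,Je}. For the Benjamin-Ono equation, general data were treated by G\'erard \cite{G24} through an explicit formula which has no known analogue here. To our knowledge, the existence of a limit for (\ref{SGP}) after the breaking time was open even for general smooth $a$ and $S$.

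For data which already oscillate at the scale $\ep$, the expected answer is the kinetic equation of soliton gases \cite{El,EK}, also known as generalized hydrodynamics \cite{BCDF,CDY}. Rigorous results of this kind concern hard rods \cite{BDS}, the box-ball system \cite{CS}, the Toda lattice at thermal equilibrium \cite{Ag}, and special soliton gases \cite{GGJMM}; see also \cite{Do}.

We treat both kinds of data at once. Recall from Zakharov and Shabat \cite{ZS} that (\ref{SGP}) is the compatibility condition of
\begin{equation}\label{Lax}
\ep\psi_x=A\psi,\qquad \ep\psi_t=B\psi ,
\end{equation}
where, with $u=u^\ep$, $\eta=|u|^2-1$ and $\la\in\C$,
\[
A=\begin{pmatrix}-i\la&u\\ \bar u&i\la\end{pmatrix},\qquad
B=2\la A+i\begin{pmatrix}-\eta&\ep u_x\\-\ep\bar u_x&\eta\end{pmatrix}.
\]
Let $\Phi^\ep(t,x,\la)$ be the matrix solution of (\ref{Lax}) which equals the identity at $(0,0)$. We say that the data have the \emph{profile} $H_0$ if
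\begin{equation}\label{profile}
\sgn(y)\,\ep\log\|\Phi^\ep(0,y,\la)\|\longrightarrow H_0(y,\la)\qquad\text{for all } y\in\R,\ \la\in\C\setminus\R .
\end{equation}
This condition involves $u_0^\ep$ only, and it always holds along a subsequence (Proposition \ref{compact}). The derivative $\partial_yH_0$ is the local Lyapunov exponent. The positive measure
\[
\rho_0=\frac1{2\pi}\,\partial_y\Delta_\la H_0 ,
\]
which is carried by $\R_y\times\R_\la$, is the local density of states. We call a function of $\la$ \emph{even} if it is invariant under $\la\mapsto\bar\la$, and we put
\[
\ell_{t,x}(\la)=(x+4t\Re\la)\,|\Im\la| .
\]
Our main result says that the profile determines the limit for all times.

\begin{Theorem}\label{main}
Assume (L) or (P), and let the data have the profile $H_0$. For every $(t,x)\in\R^2$ there is exactly one real, even, harmonic function $H(t,x,\cdot)$ on $\C\setminus\R$ such that
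\begin{itemize}
\item[(i)] for every $y\in\R$, the function $|H(t,x,\cdot)-H_0(y,\cdot)|$ extends to a subharmonic function on $\C$;
\item[(ii)] $H(t,x,\la)-\ell_{t,x}(\la)$ is $O(1+|\la|)$, and tends to $0$ as $\la\to\infty$ with $|\Im\la|\ge|\la|/2$.
\end{itemize}
For every $t$, the functions $u^\ep(t)$ have the profile $H(t,y,\la)-H(t,0,\la)$. Moreover the limit $N(t,x)=\lim_{\tau\to+\infty}2\tau\,(H(t,x,i\tau)-\tau x)$ exists, and
\[
n^\ep\to\partial_xN,\qquad j^\ep\to-\tfrac12\partial_tN\qquad\text{in }\mathcal D'(\R^2).
\]
The first convergence also holds in $\mathcal D'(\R)$ for each fixed $t$.
\end{Theorem}

The functions $H$ and $H_0$ have vertical limits at every real $\la$ (see section 4), and we use these as their values on $\R$. On the line, the limit is given by a formula of Hopf-Lax type.

\begin{Theorem}\label{formula}
In Theorem \ref{main}, assume (L). For real $g\in H^{1/2}(\R)$ with $(1+|\la|)g\in L^1(\R)$, set
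\begin{align*}
J_{t,x}(g)={}&\frac1\pi\int_\R(x+4t\la)g(\la)\,d\la-\frac1{4\pi^2}\iint\frac{|g(\la)-g(\la')|^2}{|\la-\la'|^2}\,d\la\,d\la'\\
&-\iint\big[\sgn(y)\big(g(\la)-H_0(y,\la)\big)\big]^+\,d\rho_0(y,\la),
\end{align*}
where $g$ is taken quasi-continuous. Then $H(t,x,\cdot)|_\R$ is the unique maximizer of $J_{t,x}$. The convex function $\mathcal Q(t,x)=\max J_{t,x}$ satisfies
\[
n^\ep\to2\,\partial_x^2\mathcal Q,\qquad j^\ep\to-\partial_t\partial_x\mathcal Q\qquad\text{in }\mathcal D'(\R^2).
\]
\end{Theorem}

The profile is easy to compute, and it is insensitive to small perturbations. This has the following consequences.

\begin{Corollary}\label{cor}
(1) If $u_0^\ep$ and $\tilde u_0^\ep$ each satisfy (L) or (P), and $u_0^\ep-\tilde u_0^\ep\to0$ in $L^1_{\rm loc}$, then $n^\ep-\tilde n^\ep\to0$ and $j^\ep-\tilde j^\ep\to0$ in $\mathcal D'(\R^2)$.

\noindent(2) Let $\xi$ be a complex stationary ergodic process with $|\xi|+|\xi'|\le C$. Let $a,b,S'\in L^1_{\rm loc}$, with $S$ real. Assume (L), and
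\[
u_0^\ep(x)=\big(a(x)+b(x)\xi(x/\ep)\big)e^{iS(x)/\ep}+o(1)\qquad\text{in }L^1_{\rm loc}.
\]
Then, almost surely, Theorems \ref{main} and \ref{formula} apply with the deterministic profile
\[
H_0(y,\la)=\int_0^y\gamma_{a(x),b(x)}\big(\la+\tfrac12S'(x)\big)\,dx ,
\]
where $\gamma_{a,b}$ is the Lyapunov exponent of $\psi_x=A\psi$ for the potential $a+b\xi$ with $a,b$ constant. If instead (P) holds and the data have the above form on $[-\frac12,\frac12]$, then Theorem \ref{main} applies, the integrand being extended periodically.
\end{Corollary}

In (1), Gronwall's lemma would require the data to be exponentially close. In (2), the case $b=0$ contains all the data $ae^{iS/\ep}$ of bounded energy, with any number of extrema and possibly with vacuum. In that case, for real $\la$ and with $\la_y=\la+S'(y)/2$,
\[
\partial_yH_0(y,\la)=\sqrt{(|a(y)|^2-\la_y^2)^+},\qquad
d\rho_0=\frac{|\la_y|\,\mathbf 1_{|\la_y|>|a(y)|}}{\pi\sqrt{\la_y^2-|a(y)|^2}}\,dy\,d\la .
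\]

We now return to the traveling waves. On a background with oscillations of order one, a soliton need not be recognizable from the graph of $u^\ep$. It is identified by its bound state, that is, by an exponentially localized solution of (\ref{Lax}). For $U_c(x/\ep)$ this is $\operatorname{sech}(\kappa x/\ep)(1,-1)^T$, with $\la=-c/2$. Every bound state follows a level line of $H$.

\begin{Theorem}\label{soliton}
Under the assumptions of Theorem \ref{main}, let $\la^\ep\to\la_*\in\R$, and let $\psi^\ep(t,x)=\Phi^\ep(t,x,\la^\ep)z^\ep$ with $|z^\ep|=1$.

\noindent(1) If $H(t,x,\la_*)=H_0(y,\la_*)$, then $\ep\log|\psi^\ep(t,x)|-\ep\log|\psi^\ep(0,y)|\to0$.

\noindent(2) Assume that $\limsup\ep\log|\psi^\ep(0,y)|\le-\alpha|y|$ for all $y$, with $\alpha>0$. Then
\[
Z(t)=\{x:\ H(t,x,\la_*)=0\}
\]
is a nonempty compact interval for every $t$. The quantity $\ep\log|\psi^\ep(t,x)|$ tends to $0$ for $x\in Z(t)$, and has a negative upper limit for $x\notin Z(t)$. If $\rho_0(\R\times I)=0$ for some neighborhood $I$ of $\la_*$, then $Z(t)$ is a single point.

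\noindent(3) If the background is homogeneous, that is $H_0(y,\la)=y\gamma(\la)$, then $H=x\gamma+t\gamma_1$, where $\gamma_1$ is determined by $\gamma$ through the equation of state (\ref{state}). If $\gamma(\la_*)>0$, the level lines in (1) are therefore
\[
x=y+\beta t,\qquad \beta=-\gamma_1(\la_*)/\gamma(\la_*).
\]
\end{Theorem}

The hypotheses of (2), including the last one, hold along a subsequence whenever $\|u_0^\ep-U_c(\cdot/\ep)\|_{L^\infty}\le\delta<(2-|c|)/4$; see Lemma \ref{example}. Part (3) applies to a soliton in stationary noise on a long ring. For the condensate at rest, $H=\Im\big((x+2\la t)\sqrt{\la^2-1}\big)$ in the upper half-plane, so that $\beta=-2\la_*$. Up to normalization, this is the velocity found in \cite{GZ}. We also derive the kinetic equation (Proposition \ref{kinetic}). All our statements concern weak limits and positions of bound states. We do not describe the oscillations of $u^\ep$ at the scale $\ep$.

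The proof does not solve any inverse problem. For nonreal $\la$, the transfer matrix of (\ref{Lax}) between two points $P,Q$ of space-time has a norm of order $\exp(|H(P,\la)-H(Q,\la)|/\ep)$. This matrix is entire in $\la$, so the exponent is subharmonic across the real axis. This is condition (i), and we show that it has the force of an entropy condition: it implies uniqueness.

Several ingredients are classical. The relation between Weyl functions, Lyapunov exponents and conservation laws goes back to Johnson and Moser \cite{JM}, and the subharmonicity of Lyapunov exponents was exploited by Craig and Simon \cite{CrS}. The comparison with all the states $H_0(y,\cdot)$ is modeled on Kruzhkov's inequalities \cite{Kr}. Theorem \ref{formula} is a dual and more general form of the variational principle of \cite{LL,JLM}. In generalized hydrodynamics, the integration of the kinetic equation along its characteristics appears in \cite{DSY,HD}.

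Section 2 collects estimates on the Weyl solutions, and section 3 follows them in time and passes to the limit. Section 4 contains the potential theory. The three theorems are proved in sections 5, 6 and 7. Appendix A justifies the Lax pair at the regularity of the energy, and Appendix B proves Corollary \ref{cor}. Constants $C$ may depend on $E$ but not on $\ep$, and $\|\cdot\|$ is the operator norm on $\C^2$.

\section{Weyl solutions and their properties}

In this section the time is fixed and $\Im\la>0$. Every solution of $\ep\psi_x=A\psi$ satisfies
\begin{equation}\label{flux}
\ep\,\partial_x\big(|\psi_2|^2-|\psi_1|^2\big)=-2\Im\la\,|\psi|^2 .
\end{equation}

\begin{Lemma}\label{weyl}
Let $u\in L^1_{\rm loc}$. A solution is square integrable near $+\infty$ if and only if $|\psi_1|\le|\psi_2|$ on $\R$. These solutions form a line, spanned by some $\psi^+$, and
\begin{equation}\label{tail}
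|\psi_2^+(x)|^2-|\psi_1^+(x)|^2=\frac{2\Im\la}\ep\int_x^\infty|\psi^+|^2 .
\end{equation}
The quotient $s(x,\la)=\psi^+_1/\psi^+_2$ is holomorphic in $\la$, depends continuously on $u\in L^1_{\rm loc}$, and satisfies
\begin{equation}\label{riccati}
|s|<1,\qquad \ep s_x+2i\la s=u-\bar us^2 .
\end{equation}
\end{Lemma}

\begin{proof}
The equivalence and (\ref{tail}) follow by integrating (\ref{flux}). The Wronskian of two such solutions is constant and integrable near $+\infty$, so it vanishes. For existence, take the solution equal to $(0,1)^T$ at $x=m>0$. It satisfies $|\psi_1|<|\psi_2|$ for $x\le m$, and its quotient $s_m(\la)$ at $x=0$ is holomorphic. If $\sigma$ is a limit point of $s_m(\la)$ as $m\to\infty$, the solution equal to $(\sigma,1)^T$ at $0$ satisfies $|\psi_1|\le|\psi_2|$ on $\R$. By uniqueness $s_m$ converges, and the limit is holomorphic. The same argument on limit points gives the continuity in $u$. Equation (\ref{riccati}) is a direct computation.
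\end{proof}

Symmetrically, there is a solution $\psi^-$ which is square integrable near $-\infty$, and $s^-=\psi_2^-/\psi_1^-$ satisfies $|s^-|<1$.

From now on $u=u^\ep(t)$. We write $\|f\|_p=\sup_{a\in\R}\|f\|_{L^p(a,a+1)}$ for the uniformly local norms. Conservation of energy and the inequality $|\partial_x|u|^3|\le3|u|^2|u_x|$ give, uniformly in $t$,
\begin{equation}\label{bounds}
\|\ep u_x\|_2+\|u\|_4\le C,\qquad \|u\|_\infty\le C\ep^{-1/3}.
\end{equation}
The function $d=s+iu/(2\la)$ solves
\begin{equation}\label{deq}
\ep d_x+2i\la d=\frac{i\ep u_x}{2\la}-\bar us^2 .
\end{equation}

\begin{Lemma}\label{weylbounds}
For $\Im\la>0$ we have $1-|s|\ge c_\la\ep^{1/3}$, with $c_\la>0$. For $\Im\la\ge|\la|/2$,
\[
\|s\|_4\le C|\la|^{-1},\qquad \|d\|_2\le C|\la|^{-2}.
\]
\end{Lemma}

\begin{proof}
For $x'\ge x$ we have $|\psi^+(x')|\ge|\psi^+_2(x)|e^{-(|\la|+\|u\|_\infty)(x'-x)/\ep}$. Hence (\ref{tail}) gives $1-|s|^2\ge\Im\la/(|\la|+\|u\|_\infty)$, and the first claim follows from (\ref{bounds}). Next, a bounded solution of $\ep f_x+2i\la f=g$ is given by
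\begin{equation}\label{conv}
f(x)=-\frac1\ep\int_x^\infty e^{2i\la(x'-x)/\ep}g(x')\,dx' ,
\end{equation}
so that $\|f\|_p\le\|g\|_p/(2\Im\la)$. We apply this to (\ref{riccati}), whose right side is at most $2|u|$ in modulus. We then apply it to (\ref{deq}), using $\|\bar us^2\|_2\le\|u\|_4\|s\|_4$.
\end{proof}

\section{The evolution of the Weyl solutions}

We write $P=(t,x)$ and $Q$ for points of $\R^2$. The following lemma is proved in Appendix A.

\begin{Lemma}\label{lax}
There is a continuous function $\Phi^\ep:\R^2\times\C\to SL_2(\C)$, entire in $\la$ and of class $H^1_{\rm loc}$ in $P$, which solves (\ref{Lax}) with $\Phi^\ep(0,0,\la)=I$. It satisfies $\Phi^\ep(P,\bar\la)=\sigma_1\overline{\Phi^\ep(P,\la)}\sigma_1$, where $\sigma_1$ exchanges the two coordinates. For $\Im\la>0$ and every $t$, the functions
\[
\psi^+=\Phi^\ep\begin{pmatrix}s(0,0,\la)\\1\end{pmatrix},\qquad \psi^-=\Phi^\ep\begin{pmatrix}1\\s^-(0,0,\la)\end{pmatrix}
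\]
are the Weyl solutions of the potential $u^\ep(t)$.
\end{Lemma}

We define
\[
H^\ep(P,\la)=-\ep\log|\psi_2^+(P,\la)|,\qquad
\Lambda^\ep(P,Q,\la)=\ep\log\big\|\Phi^\ep(P,\la)\Phi^\ep(Q,\la)^{-1}\big\| .
\]
The function $H^\ep$ is harmonic for $\Im\la>0$, because $\psi^+_2$ does not vanish. We extend it evenly. The function $\Lambda^\ep$ is nonnegative, even and subharmonic on all of $\C$, and it is symmetric in $P,Q$. By (\ref{Lax}), the difference $F^\ep=H^\ep-\ell_{t,x}$ vanishes at $P=0$ and satisfies, for $\Im\la>0$,
\begin{equation}\label{dF}
F^\ep_x=-\Re(\bar us),\qquad F^\ep_t=-\Re(2\la\bar us-i\ep\bar u_xs).
\end{equation}
Since $n^\ep_t+2j^\ep_x=0$, there is a continuous function $N^\ep$ with $N^\ep_x=n^\ep$, $N^\ep_t=-2j^\ep$ and $N^\ep(0,0)=0$.

\begin{Lemma}\label{estimates}
Let $\omega(r)=r+\sqrt r$. Then
\begin{align}
|F^\ep(P,\la)-F^\ep(Q,\la)|&\le C(1+|\la|)\,\omega(|P-Q|),&&\Im\la>0,\label{holder}\\
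\Lambda^\ep(P,Q,\la)&\le C(1+|\la|^2)\,\omega(|P-Q|),&&\la\in\C,\label{Lbound}\\
\Big|F^\ep(P,\la)-\Re\frac{iN^\ep(P)}{2\la}\Big|&\le C(1+|P|)\,|\la|^{-2},&&\Im\la\ge|\la|/2 .\label{expansion}
\end{align}
\end{Lemma}

\begin{proof}
Let $f\in H^1_{\rm loc}(\R^2)$ be continuous, with $\|f_x(t)\|_2+\|f_t(t)\|_2\le M$ for almost every $t$. If $r=|P-Q|\le1$, we compare $f(P)$ and $f(Q)$ with the averages of $f$ over an interval of length $r$ containing both abscissas. This gives $|f(P)-f(Q)|\le3M\sqrt r$. Hence $|f(P)-f(Q)|\le CM\omega(|P-Q|)$ for all $P,Q$. By (\ref{bounds}) and (\ref{dF}), the choice $f=F^\ep$ proves (\ref{holder}). The choice $f=\ep\log|\Phi^\ep z|$, for which $|f_x|\le\|A\|$ and $|f_t|\le\|B\|$ whatever the vector $z\neq0$, proves (\ref{Lbound}).

Multiplying (\ref{deq}) by $-i\bar u$, we find
\[
2\la\bar us-i\ep\bar u_xs=-in^\ep+\frac{ij^\ep}\la+i\ep(\bar ud)_x-2i\ep\bar u_xd+i(\bar us)^2 .
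\]
Therefore $R=F^\ep-\Re(iN^\ep/2\la)$ satisfies
\[
R_x=-\Re(\bar ud),\qquad R_t=\Im\big(\ep(\bar ud)_x-2\ep\bar u_xd+(\bar us)^2\big).
\]
By Lemma \ref{weylbounds}, the functions $\bar ud$, $\ep\bar u_xd$ and $(\bar us)^2$ are $O(|\la|^{-2})$ in the norm $\|\cdot\|_1$. For a fixed test function $\chi$ of integral $1$, it follows that $\|R_x\|_1$ and $\frac d{dt}\int\chi R\,dx$ are $O(|\la|^{-2})$. As $R(0,0)=0$, this proves (\ref{expansion}).
\end{proof}

\begin{Lemma}\label{hyperbolic}
For fixed $\la\notin\R$, uniformly in $P$ and $Q$,
\[
\Lambda^\ep(P,Q,\la)=|H^\ep(P,\la)-H^\ep(Q,\la)|+O\big(\ep\log(2/\ep)\big).
\]
\end{Lemma}

\begin{proof}
We may take $\Im\la>0$. Let $M=\left(\begin{smallmatrix}1&s\\ s^-&1\end{smallmatrix}\right)$. The matrix $\Phi^\ep(P)\Phi^\ep(Q)^{-1}$ maps $\psi^\pm(Q)$ to $\psi^\pm(P)$, so it equals
\[
M(P)\begin{pmatrix}\psi_1^-(P)/\psi_1^-(Q)&0\\0&\psi_2^+(P)/\psi_2^+(Q)\end{pmatrix}M(Q)^{-1}.
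\]
By Lemma \ref{weylbounds}, $c_\la\ep^{1/3}\le|\det M|\le2$. Hence $\log\|M^{\pm1}\|=O(\log(2/\ep))$. The product of the two diagonal entries is $\det M(Q)/\det M(P)$. The logarithms of their moduli are therefore $\pm(H^\ep(P)-H^\ep(Q))/\ep+O(\log(2/\ep))$, and the lemma follows.
\end{proof}

\begin{Proposition}\label{compact}
Every subsequence of $H^\ep$ has a further subsequence which converges locally uniformly on $\R^2\times(\C\setminus\R)$. Any limit $H$ satisfies condition (ii) of Theorem \ref{main}, and
\begin{gather}
\Delta_\la|H(P,\cdot)-H(Q,\cdot)|\ge0\quad\text{in }\mathcal D'(\C),\qquad\text{for all }P,Q,\label{entropy}\\
H(t,x',\la)-H(t,x,\la)\ge(x'-x)|\Im\la|\qquad\text{for }x\le x'.\label{monotone}
\end{gather}
Along this subsequence, $u^\ep(t)$ has the profile $H(t,y,\la)-H(t,0,\la)$ for every $t$.
\end{Proposition}

\begin{proof}
Compactness follows from (\ref{holder}) and from harmonicity in $\la$. Taking $\la=i$ in (\ref{expansion}) shows that $N^\ep(P)$ is bounded. Hence (\ref{holder}) and (\ref{expansion}) give (ii). By Lemma \ref{hyperbolic} and (\ref{Lbound}),
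\begin{equation}\label{L1}
\Lambda^\ep(P,Q,\cdot)\to|H(P,\cdot)-H(Q,\cdot)|\quad\text{pointwise on $\C\setminus\R$ and in }L^1_{\rm loc}(\C),
\end{equation}
which proves (\ref{entropy}). By (\ref{flux}), the function $-\frac\ep2\log(|\psi_2^+|^2-|\psi_1^+|^2)$ has an $x$-derivative at least $\Im\la$. It differs from $H^\ep$ by $-\frac\ep2\log(1-|s|^2)$, which tends to $0$. This proves (\ref{monotone}). The last assertion follows from (\ref{L1}) and (\ref{monotone}).
\end{proof}

\section{Functions with subharmonic modulus}

Let $\mathcal S$ be the space of differences of two locally bounded subharmonic functions on $\C$. We use the following standard facts, for which see \cite{AH,La}.

Every point of $\C$ is a Lebesgue point of every $f\in\mathcal S$, by upper semicontinuity and the sub-mean inequality. Thus $f$ is determined everywhere by its values off $\R$. Identities and weak inequalities between Lipschitz functions of elements of $\mathcal S$ extend in the same way from $\C\setminus\R$ to $\C$. If $f$ is harmonic off $\R$, the mean value property shows that $f(\la+i0)=f(\la)$ for every real $\la$.

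Moreover $\mathcal S\subset H^1_{\rm loc}$, and the Radon measure $\Delta f$ does not charge polar sets. A function $\varphi\in H^1_{\rm loc}(\C)$ has Lebesgue points outside a polar set, and its Lebesgue values form its quasi-continuous representative. By mollification of $\varphi$ we get
\begin{equation}\label{green}
\int\varphi\,d(\Delta f)=-\int_\C\nabla f\cdot\nabla\varphi\qquad\text{for $\varphi\in H^1\cap L^\infty$ with compact support.}
\end{equation}

The next lemma is a form of Kato's inequality; compare \cite{BP}.

\begin{Lemma}\label{kato}
Let $f\in L^\infty_{\rm loc}(\C)$ be real, even, and harmonic off $\R$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Delta|f|\ge0$;
\item[(b)] $\Delta f^+\ge0$ and $\Delta f^-\ge0$;
\item[(c)] $f\in\mathcal S$, and the measure $f\Delta f$ is nonnegative.
\end{itemize}
\end{Lemma}

\begin{proof}
Each condition implies $f\in H^1_{\rm loc}$. Indeed, (b) implies (a). Under (a) we have $|f|\in H^1_{\rm loc}$ and $|\nabla f|=|\nabla|f||$ almost everywhere off $\R$. So $f$ is of class $H^1$ on upper half-discs, and it is even.

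Let $\chi_\delta=\min(f^+/\delta,1)$, and let $\varphi\ge0$ be a test function. Consider the inequality
\begin{equation}\label{test}
\int\nabla f\cdot\nabla(\varphi\chi_\delta)\le0 .
\end{equation}
It holds under (a), because $\nabla(\varphi\chi_\delta)=0$ almost everywhere on $\{f\le0\}$, so that $f$ may be replaced by $|f|$. It holds under (c), by (\ref{green}). Since $\nabla f\cdot\nabla\chi_\delta\ge0$, (\ref{test}) implies $\int\chi_\delta\nabla f\cdot\nabla\varphi\le0$. Letting $\delta\to0$ we get $\Delta f^+\ge0$. The same applies to $-f$, so each of (a) and (c) implies (b).

Finally assume (b). Then $f\in\mathcal S$ and (\ref{test}) holds. By (\ref{green}), $\chi_\delta\Delta f\ge0$, so $\Delta f\ge0$ on $\{f>0\}$. In the same way $\Delta f\le0$ on $\{f<0\}$.
\end{proof}

We call $K(y,\la)$ \emph{admissible} if $K(0,\cdot)=0$, if $y\mapsto K(y,\cdot)$ is continuous with values in $L^\infty_{\rm loc}(\C)$, and if for $y<y'$ the function $K(y',\cdot)-K(y,\cdot)$ is even, harmonic off $\R$, subharmonic on $\C$, and at least $(y'-y)|\Im\la|$. In that case $K(y,\cdot)\in\mathcal S$, and $K(\cdot,\la)$ is continuous and nondecreasing for every $\la\in\C$. By Proposition \ref{compact} and (\ref{holder}), every profile is admissible. In particular $\rho_0$ is a positive measure which does not charge the lines $\{y\}\times\R$.

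\begin{Lemma}\label{graph}
Let $K$ be admissible. Let $h\in L^\infty_{\rm loc}(\C)$ be real, even and harmonic off $\R$, with $\Delta|h-K(y,\cdot)|\ge0$ for all $y$. Then $h\in\mathcal S$. With $\mu=\frac1{2\pi}\Delta h$ and $\mu_y=\frac1{2\pi}\Delta K(y,\cdot)$, the following hold.

\noindent(1) $\mu\ge\mu_y$ on $\{h>K(y,\cdot)\}$, and $\mu\le\mu_y$ on $\{h<K(y,\cdot)\}$.

\noindent(2) $\inf_yK(y,\la)\le h(\la)\le\sup_yK(y,\la)$ for every $\la\in\C$.

\noindent(3) As $y\to\pm\infty$, the mass of $(\mu-\mu_y)^\pm$ on any compact set tends to $0$.
\end{Lemma}

\begin{proof}
Lemma \ref{kato} gives $h\in\mathcal S$ and (1). It also shows that $f_y=(h-K(y,\cdot))^+$ is subharmonic. As $y\to+\infty$, $f_y$ decreases to a nonnegative subharmonic function. This limit vanishes off $\R$, because $K(y,\la)\ge y|\Im\la|$. By the sub-mean inequality it vanishes everywhere, which is the upper bound in (2). Moreover $f_y\to0$ in $L^1_{\rm loc}$, so the positive measures $\Delta f_y$ tend to $0$ on compact sets. Since $(h-K(y,\cdot))^-$ is subharmonic too, $2\pi(\mu-\mu_y)\le\Delta f_y$. This gives (3) for $y\to+\infty$. The other halves are symmetric.
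\end{proof}

\section{Proof of Theorem \ref{main}}

We first prove uniqueness. Let $h$ and $\tilde h$ satisfy (i) and (ii) at the same point $(t,x)$. We apply Lemma \ref{graph} to both, with $K=H_0$.

Suppose that $h(\la)>\tilde h(\la)$ at some $\la$. By part (2) of the lemma and the continuity of $H_0(\cdot,\la)$, there is a rational $y$ such that
\[
\tilde h(\la)<H_0(y,\la)<h(\la).
\]
On the Borel set where these two inequalities hold for a given $y$, part (1) gives $\tilde\mu\le\mu_y\le\mu$. Countably many such sets cover $\{h>\tilde h\}$, so $\mu\ge\tilde\mu$ there. Exchanging $h$ and $\tilde h$, we obtain
\[
(h-\tilde h)\,\Delta(h-\tilde h)\ge0 .
\]
By Lemma \ref{kato}, $|h-\tilde h|$ is subharmonic on $\C$. By (ii), it is bounded where $|\Im\la|\ge|\la|/2$, and it grows at most linearly in the two remaining sectors, whose opening is $\pi/3$. By the Phragm\'en-Lindel\"of principle it is bounded on $\C$, and so it is constant. As it tends to $0$ along the imaginary axis, $h=\tilde h$.

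Now let $H$ be any limit given by Proposition \ref{compact}. Then $H(0,y,\cdot)=H_0(y,\cdot)$, so (\ref{entropy}) with $Q=(0,y)$ is condition (i). Condition (ii) holds as well. This proves existence. By uniqueness, the whole sequence $H^\ep$ converges to $H$, and the assertion on the profile of $u^\ep(t)$ follows.

Finally, (\ref{expansion}) gives $|2\tau F^\ep(P,i\tau)-N^\ep(P)|\le C(1+|P|)/\tau$ uniformly in $\ep$. For each $\tau$, $F^\ep(\cdot,i\tau)$ converges locally uniformly. Hence $N^\ep$ converges locally uniformly, and its limit is the function $N$ of the theorem. It remains to differentiate in $x$ and $t$. \qed

\section{Proof of Theorem \ref{formula}}

In this section we assume (L).

\subsection{A trace inequality}

We need the decay of $H$ along the real axis. It comes from a semiclassical version of the trace formula for the energy, for which see \cite{KL}.

\begin{Lemma}\label{trace}
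The function $T(\la)=\sup_yH_0(y,\la)-\inf_yH_0(y,\la)$ satisfies
\[
\int_{\R\setminus[-1,1]}|\la|\sqrt{\la^2-1}\;T(\la)\,d\la\le C .
\]
\end{Lemma}

\begin{proof}
For $\Im\la>0$ let $k=\sqrt{\la^2-1}$ with $\Im k>0$, and $w=\la-k$. Then $|w|<1$ and $w^2-2\la w+1=0$. At time $0$ we set
\[
D=s+iwu,\qquad r=\bar us+iw=\bar uD-iw\eta .
\]
From (\ref{riccati}) we obtain
\begin{gather}
\ep D_x+2ikD=iw(\ep u_x+\eta s)-rD,\label{Deq}\\
2ikr=\eta-wj^\ep-\ep\big(r+\tfrac i2w\eta\big)_x+\ep\bar u_xD-r^2 .\label{req}
\end{gather}

Take $\la=i\tau$ with $\tau\ge2$. Then $k$ and $w$ are purely imaginary, $\Im k\ge\tau$ and $|w|\le1/(2\tau)$. Where $|u|\le\tau$, we have $|r|\le3\tau/2$ and $|r|\le\tau|D|+|\eta|/\tau$. Where $|u|>\tau$, we have $|u|^2\le2\eta$, $|r|\le2|u|$ and $|D|\le2|u|/\tau$. Thus everywhere
\[
|rD|\le\tfrac32\tau|D|+8|\eta|/\tau,\qquad |r|\le\tau|D|+4|\eta|/\tau .
\]
We solve (\ref{Deq}) by (\ref{conv}), with $k$ in place of $\la$. This gives $|D|\le G*(\frac32\tau|D|+C\sqrt{e^\ep}/\tau)$, where $G\ge0$ has integral at most $1/(2\tau)$. Since $D$ is bounded, this inequality can be iterated, and we get
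\begin{equation}\label{Dr}
\|D\|_{L^2(\R)}\le C\tau^{-2},\qquad \|r\|_{L^2(\R)}\le C\tau^{-1}.
\end{equation}

Fix $y>0$. The holomorphic functions $-\int_{-y}^yr\,dx$ are bounded on the upper half-plane, uniformly in $\ep$. Let $\Gamma$ be the limit of a subsequence. By (\ref{dF}),
\[
\Re\Gamma=T_y-2y\Im k,\qquad T_y=H_0(y,\cdot)-H_0(-y,\cdot).
\]
We integrate (\ref{req}) over $[-y,y]$ and take real parts, at $\la=i\tau$ and at $\la=2i\tau$. The term $wj^\ep$ is purely imaginary. The boundary terms tend to $0$ by (\ref{bounds}). The term $\eta$ is the same at both points. By (\ref{Dr}) we conclude that
\[
\big|\Im\big((k\Gamma)(i\tau)-(k\Gamma)(2i\tau)\big)\big|\le C\tau^{-2},
\]
with $C$ independent of $y$. Let $\phi_\tau(\la)=4\tau^4(\la^2+\tau^2)^{-1}(\la^2+4\tau^2)^{-1}$. By the residue theorem,
\begin{equation}\label{residue}
\Re\int_\R\la k\Gamma\phi_\tau\,d\la=\Re\Big(\frac{4\pi i\tau^2}3\big((k\Gamma)(i\tau)-(k\Gamma)(2i\tau)\big)\Big)\le C .
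\end{equation}

For $|\la|>1$ the real part of the integrand is $|\la|\sqrt{\la^2-1}\,T_y\phi_\tau$. On $(-1,1)$ it is $-\la\sqrt{1-\la^2}\,\phi_\tau\Im\Gamma$. The even extension of $\Im k$ is harmonic across $(-1,1)$, so that of $\Re\Gamma$ is subharmonic there. By the Cauchy-Riemann equations, its Laplacian is the distribution $-2\frac d{d\la}\Im\Gamma(\la+i0)$ on that interval. So $\Im\Gamma$ is nonincreasing on $(-1,1)$. Since $\la\sqrt{1-\la^2}\phi_\tau$ is odd and has the sign of $\la$, this interval contributes a nonnegative amount to (\ref{residue}). We drop it, and let $\tau\to\infty$ and then $y\to\infty$, by monotone convergence.
\end{proof}

\subsection{The Euler-Lagrange relation}

Fix $(t,x)$. Let $h=H(t,x,\cdot)$, and let $\mu,\mu_y$ be as in Lemma \ref{graph} with $K=H_0$. Choose a finite positive measure $m$ on $\R$ whose null sets are those common to $|\mu|$ and all the $|\mu_y|$. It does not charge polar sets. We write $\mu=\theta m$, and we disintegrate $d\rho_0=d\nu_\la(y)\,dm(\la)$. The last integral in $J_{t,x}(g)$ is then $\int W_\la(g(\la))\,dm$, where
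\[
W_\la(z)=\int\big[\sgn(y)(z-H_0(y,\la))\big]^+d\nu_\la(y).
\]
The function $W_\la$ is convex, takes values in $[0,\infty]$, and vanishes at $0$.

\begin{Lemma}\label{subgradient}
For $m$-almost every $\la$, $W_\la(h(\la))$ is finite and
\[
W_\la(z)\ge W_\la(h(\la))+\theta(\la)\,(z-h(\la))\qquad\text{for all }z\in\R .
\]
\end{Lemma}

\begin{proof}
The density of $\mu_y$ with respect to $m$ is $\theta_y=\nu_\la([0,y))$ for $y\ge0$, and $\theta_y=-\nu_\la([y,0))$ for $y<0$. For almost every $\la$, the measure $\nu_\la$ is locally finite and has no atom at $0$. By Lemma \ref{graph} we may also assume that $\theta_{-\infty}\le\theta\le\theta_{+\infty}$, and that for all rational $y$
\begin{equation}\label{order}
H_0(y,\la)<h\ \Longrightarrow\ \theta_y\le\theta,\qquad H_0(y,\la)>h\ \Longrightarrow\ \theta_y\ge\theta .
\end{equation}

Fix such a $\la$. For $\theta_{-\infty}<p<\theta_{+\infty}$, let $Y(p)=\sup\{y:\theta_y\le p\}$ and $\zeta(p)=H_0(Y(p),\la)$. The map $Y$ sends Lebesgue measure to $\nu_\la$, and $Y(p)$ has the sign of $p$ for almost every $p$. The function $\zeta$ is nondecreasing, with $p\,\zeta(p)\ge0$. Hence
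\[
W_\la(z)=\int_{\theta_{-\infty}}^{\theta_{+\infty}}\big[\sgn(p)(z-\zeta(p))\big]^+dp=\sup_{\sigma\in[\theta_{-\infty},\theta_{+\infty}]\cap\R}\ \int_0^\sigma(z-\zeta(p))\,dp .
\]
If $\zeta(p)>h$, continuity provides a rational $y<Y(p)$ with $H_0(y,\la)>h$, and (\ref{order}) gives $\theta\le\theta_y\le p$. In the same way, $\zeta(p)<h$ implies $\theta\ge p$. Thus $\zeta\le h$ to the left of $\theta$ and $\zeta\ge h$ to its right. For $z=h$ the supremum is therefore finite and attained at $\sigma=\theta$. Using this value of $\sigma$ for an arbitrary $z$ gives the inequality.
\end{proof}

\subsection{Conclusion}

Let $F=h-\ell_{t,x}$. On the real axis $F=h$, and $|h|\le T$ by Lemma \ref{graph} (2). We also have $|F|\le C(1+|\la|)$, with $C$ now depending on $(t,x)$. By Lemma \ref{trace}, $(1+\la^2)F\in L^1(\R)$, and hence $F\in L^2(\R)$.

The Poisson integral of $F|_\R$ is $O(1+|\la|)$, as one sees by splitting the integral at $|\la'|=2|\la|+1$. Its difference with $F$ is harmonic and $O(1+|\la|)$ in the upper half-plane, with zero boundary values. By reflection this difference is a multiple of $\Im\la$, and by (ii) it vanishes. So $F$ is the Poisson integral of its boundary values. It follows that
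\begin{equation}\label{moment}
N(t,x)=\frac2\pi\int_\R h\,d\la,\qquad \int_{\{\la\in\C:\,|\la|<R\}}F^2\le CR .
\end{equation}

The Laplacian of $\ell_{t,x}$ is the measure $2(x+4t\la)\,d\la$ on $\R$. Hence (\ref{green}) gives
\begin{equation}\label{weak}
\frac1{2\pi}\int_\C\nabla F\cdot\nabla\varphi+\int\varphi\,d\mu=\frac1\pi\int_\R(x+4t\la)\varphi\,d\la
\end{equation}
for all $\varphi\in H^1\cap L^\infty$ with compact support. We take $\varphi=\chi_R^2F$, where $\chi_R$ is a standard cutoff at the scale $R$, and we find
\[
\frac1{2\pi}\int_\C|\nabla(\chi_RF)|^2+\int\chi_R^2\,h\,d\mu=\frac1\pi\int_\R(x+4t\la)\chi_R^2h\,d\la+\frac1{2\pi}\int_\C F^2|\nabla\chi_R|^2\le C .
\]
Now $h\mu\ge0$, by Lemma \ref{graph} (1) with $y=0$. Therefore $\nabla F\in L^2(\C)$ and $\int h\,d\mu<\infty$. Lemma \ref{subgradient} with $z=0$ gives $\int W_\la(h)\,dm\le\int h\,d\mu$. So $h|_\R$ is a competitor, and $J_{t,x}(h)$ is finite.

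Let $g$ be a competitor with $J_{t,x}(g)>-\infty$. We extend it to $\C$ by its even Poisson integral. By Douglas' formula,
\[
J_{t,x}(g)=\frac1\pi\int_\R(x+4t\la)g\,d\la-\frac1{4\pi}\int_\C|\nabla g|^2-\int W_\la(g)\,dm .
\]
We denote the right side by $\tilde J(g)$; it also makes sense for functions on $\C$ which are not harmonic off $\R$. By (\ref{weak}) and Lemma \ref{subgradient},
\begin{equation}\label{concave}
\tilde J(F+\varphi)\le\tilde J(F)-\frac1{4\pi}\int_\C|\nabla\varphi|^2
\end{equation}
for $\varphi$ as in (\ref{weak}). Choose logarithmic cutoffs $0\le\vartheta_l\le1$ with compact support, such that $\vartheta_l\to1$ pointwise and $l\|\nabla\vartheta_l\|_{L^2(\C)}\to0$. Set $\varphi_l=\vartheta_l\max(-l,\min(g-F,l))$. Then $\nabla\varphi_l\to\nabla(g-F)$ in $L^2(\C)$. The function $F+\varphi_l$ lies between $F$ and $g$, so $W_\la(F+\varphi_l)\le W_\la(F)+W_\la(g)$. By dominated convergence, (\ref{concave}) holds for $\varphi=g-F$. Thus $h|_\R$ is the unique maximizer.

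The function $\mathcal Q$ is a maximum of affine functions of $(t,x)$, so it is convex. By (\ref{moment}), $N(t,x)/2$ is a subgradient of $\mathcal Q(t,\cdot)$ at $x$. Since $N$ is continuous, $N=2\partial_x\mathcal Q$, and Theorem \ref{main} completes the proof. \qed

\section{The motion of the traveling waves}

\subsection{The kinetic equation}

\begin{Lemma}\label{eos}
Let $K(y,\la)=y\gamma(\la)$ be admissible, and put $\rho=\frac1{2\pi}\Delta\gamma$. Let $\gamma_1\in L^\infty_{\rm loc}(\C)$ be real, even and harmonic off $\R$. Then $\Delta|\gamma_1-y\gamma|\ge0$ for all $y$ if and only if $\gamma_1\in\mathcal S$ and, for some $v\in L^1_{\rm loc}(\rho)$,
\begin{equation}\label{state}
\Delta\gamma_1=-2\pi v\rho,\qquad \gamma_1+v\gamma=0\quad\rho\text{-almost everywhere.}
\end{equation}
\end{Lemma}

\begin{proof}
Assume the inequalities. By Lemma \ref{graph} (3), $\Delta\gamma_1$ vanishes on bounded $\rho$-null sets, which defines $v$. By part (1) of the same lemma, $(\gamma_1-y\gamma)(-v-y)\ge0$ for all rational $y$, $\rho$-almost everywhere. Letting $y$ tend to $-v$ from both sides, we get $\gamma_1+v\gamma=0$. Conversely, (\ref{state}) gives $(\gamma_1-y\gamma)\Delta(\gamma_1-y\gamma)=2\pi(v+y)^2\gamma\rho\ge0$, and Lemma \ref{kato} applies.
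\end{proof}

Up to renormalization at infinity, $\gamma$ and $-\gamma_1$ are the logarithmic potentials of $\rho$ and $v\rho$. So (\ref{state}) is a rigorous form of the equation of state of soliton gases \cite{El,EK}, which formally reads $\int\log|\la-\la'|\,(v(\la)-v(\la'))\,d\rho(\la')=0$.

\begin{Proposition}\label{kinetic}
In Theorem \ref{main}, the functions $\gamma=\partial_xH$ and $\gamma_1=\partial_tH$ satisfy (\ref{state}) for almost every $(t,x)$. Consequently $\partial_t\rho+\partial_x(v\rho)=0$ in the sense of distributions.
\end{Proposition}

\begin{proof}
By (\ref{dF}), $|\nabla_{t,x}H|\le C(1+|\la|^2)f(t,x)$, where $f$ is a weak limit in $L^2_{\rm loc}$ of $1+|u^\ep|+\ep|u_x^\ep|$. So, for almost every $(t,x)$, the functions $\gamma$ and $\gamma_1$ are locally bounded, even, and harmonic off $\R$. The difference quotients of $H$ in any fixed direction of the $(t,x)$ plane converge in $L^2_{\rm loc}(\R^2\times\C)$. We apply (\ref{entropy}) and (\ref{monotone}) to them, in the directions $(0,1)$ and $(1,-y)$ with $y$ rational. For almost every $(t,x)$ we find that $y\gamma$ is admissible, and that $\Delta|\gamma_1-y\gamma|\ge0$ for rational $y$, hence for all $y$. Lemma \ref{eos} gives (\ref{state}). The conservation law is the Laplacian of the identity $\partial_t\gamma=\partial_x\gamma_1$.
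\end{proof}

\subsection{Proof of Theorem \ref{soliton}}

The number $\Lambda^\ep(P,Q,\la^\ep)$ is at most the average of $\Lambda^\ep(P,Q,\cdot)$ over the disc of center $\la^\ep$ and radius $\delta$. We let $\ep\to0$, using (\ref{L1}) and (\ref{Lbound}). We then let $\delta\to0$, using that $\la_*$ is a Lebesgue point. This yields
\begin{equation}\label{hartogs}
\limsup_{\ep\to0}\big|\ep\log|\psi^\ep(P)|-\ep\log|\psi^\ep(Q)|\big|\le|H(P,\la_*)-H(Q,\la_*)| ,
\end{equation}
and (1) follows.

Under the assumption of (2), (\ref{hartogs}) gives $|H_0(y,\la_*)|\ge\alpha|y|$. So the continuous nondecreasing function $H_0(\cdot,\la_*)$ maps $\R$ onto $\R$, and vanishes only at $0$. Given $(t,x)$, choose $y$ with $H_0(y,\la_*)=H(t,x,\la_*)$. Then $y=0$ if and only if $x\in Z(t)$, and the assertions on $\psi^\ep$ follow from (1).

Next we apply Lemma \ref{graph} (2) to $K(x,\cdot)=H(t,x,\cdot)-H(t,0,\cdot)$ and $h=H_0(y,\cdot)-H(t,0,\cdot)$, as (\ref{entropy}) allows. Since $y$ is arbitrary, the continuous nondecreasing function $H(t,\cdot,\la_*)$ is unbounded above and below. Hence $Z(t)$ is a nonempty compact interval. If $\rho_0(\R\times I)=0$, then Lemma \ref{graph} (3) with $K=H_0$ shows that every $H(t,x,\cdot)$ is harmonic near $\la_*$. For $x<x'$, the function $H(t,x',\cdot)-H(t,x,\cdot)$ is then harmonic near $\la_*$, nonnegative, and not identically zero. So it is positive at $\la_*$, and $Z(t)$ is a point.

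For (3), put $\gamma_1=H(1,0,\cdot)$, and recall that $\gamma=H(0,1,\cdot)$. The modulus of every real linear combination of $\gamma$ and $\gamma_1$ is subharmonic. Hence $x\gamma+t\gamma_1$ satisfies (i) and (ii) at $(t,x)$, and it equals $H(t,x,\cdot)$ by uniqueness. By Lemma \ref{eos} and uniqueness again, $\gamma_1$ is the only even solution of (\ref{state}) in $\mathcal S$ which satisfies (ii) at $(1,0)$. \qed

\subsection{Perturbations of a dark soliton}

\begin{Lemma}\label{example}
Assume (L) and $\|u_0^\ep-U_c(\cdot/\ep)\|_{L^\infty}\le\delta<(2-|c|)/4$. Then, along a subsequence, all the hypotheses of Theorem \ref{soliton} (2) hold, with $|\la_*+c/2|\le\delta$ and $I=(-1+\delta,1-\delta)$.
\end{Lemma}

\begin{proof}
The first equation of (\ref{Lax}) is the eigenvalue problem for the self-adjoint operator $\left(\begin{smallmatrix}i\ep\partial_x&-iu\\ i\bar u&-i\ep\partial_x\end{smallmatrix}\right)$. For $u=U_c(\cdot/\ep)$, it has the eigenvalue $-c/2$ and the essential spectrum $\R\setminus(-1,1)$. Passing to $u_0^\ep$ is a perturbation of norm at most $\delta$. The new operator has no essential spectrum in $I$, and it has a point of spectrum $\la^\ep$ within $\delta$ of $-c/2$. As $|c|/2+\delta<1-\delta$, this point is an eigenvalue. We take for $\psi^\ep(0,\cdot)$ the eigenfunction with $|\psi^\ep(0,0)|=1$.

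Let $\delta'>\delta$ and $U_+=U_c(+\infty)$. There is $R$ such that $|u_0^\ep-U_+|\le\delta'$ for $x\ge R\ep$. For any solution of $\ep\psi_x=A\psi$, the function $p=2\Re(\overline{U_+}\psi_1\overline{\psi_2})$ satisfies $|p|\le|\psi|^2$ and, on this half-line,
\begin{equation}\label{cone}
\ep p_x\ge2(1-\delta'-|\Re\la|)\,|\psi|^2 .
\end{equation}
Take $\delta'$ such that $\alpha=1-\delta'-\delta-|c|/2>0$. For the eigenfunction, (\ref{cone}) gives $2\alpha\int_x^\infty|\psi|^2\le\ep|\psi(x)|^2$. Since $A$ is bounded, it follows that $|\psi^\ep(0,y)|\le Ce^{-\alpha y/\ep}$ for $y\ge0$.

In the basis $(U_+,\pm1)^T$, the form $p$ is $2(|z_1|^2-|z_2|^2)$. Let $M$ be the transfer matrix from $R\ep$ to $y>0$ in this basis, and let $|\Re\la|<1-\delta'$. By (\ref{cone}), $M$ does not decrease $p$. Therefore $|M_{11}|\ge\max(1,|M_{12}|,|M_{21}|)$, and $\det M=1$ gives $|M_{22}|\le2|M_{11}|$. So $H_0(y,\cdot)$ is the limit of the harmonic functions $\ep\log|M_{11}|$ in this strip, and it is harmonic there. The case $y<0$ is symmetric. Letting $\delta'\to\delta$, we get $\rho_0(\R\times I)=0$.
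\end{proof}

\section{Appendix A}

We prove Lemma \ref{lax}, with $\ep$ fixed. Under (L) or (P), equation (\ref{SGP}) is globally well posed and conserves the energy; see \cite{Ga,G08} for the case of the line. By persistence of regularity and continuous dependence, mollifying the datum produces smooth solutions $u_m$. These are bounded with all their derivatives on every strip $|t|\le T$, and they converge to $u$ in $C([-T,T];H^1_{\rm loc})$.

For $u_m$ we have $\ep A_t-\ep B_x+[A,B]=0$. So there is a smooth solution $\Phi_m$ of (\ref{Lax}), entire in $\la$, with determinant $1$ and with the stated symmetry. The matrix $B_m$ is bounded on strips. Hence $\Phi_m(t,x)\Phi_m(0,x)^{-1}$ is bounded in $x$ for each $t$, and the evolution preserves square integrability near $\pm\infty$. The lemma therefore holds for $u_m$.

Write $\Phi_m(t,x)=M_m(t,x)\Phi_m(t,0)$. The spatial transfer matrices $M_m$ converge locally uniformly in $(t,x,\la)$. Restrict $(t,\la)$ to a bounded set. For a small fixed $\delta$, the matrices $K_m=\int_0^\delta M_m\,dx$ have uniformly bounded inverses. The matrix $X_m=K_m\Phi_m(t,0)=\int_0^\delta\Phi_m\,dx$ solves
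\[
\ep\,\partial_tX_m=\Big(\int_0^\delta B_mM_m\,dx\Big)K_m^{-1}X_m .
\]
The coefficient and the initial value of this equation converge uniformly. Thus $X_m$ converges, and $\Phi_m$ converges locally uniformly to some $\Phi^\ep$. Since $A_m$ and $B_m$ converge in $C([-T,T];L^2_{\rm loc})$, the limit is of class $H^1_{\rm loc}$ and solves (\ref{Lax}), the first equation holding for every $t$. By Lemma \ref{weyl}, the Weyl functions at $(0,0)$ converge. The inequalities $|\psi_1^+|\le|\psi_2^+|$ and $|\psi_2^-|\le|\psi_1^-|$ pass to the limit, and they characterize the Weyl solutions. \qed

\section{Appendix B}

We prove Corollary \ref{cor}. Fix $\Im\la>0$. For $p\in L^1_{\rm loc}$ and real $V\in L^1_{\rm loc}$, let $\mathfrak s(p,V)$ be the value at $0$ of the function $s$ of Lemma \ref{weyl}, for $\ep=1$ and the potential $p(z)\exp(2i\int_0^zV)$. The function $\mathfrak s$ is continuous and bounded on the metric space $L^1_{\rm loc}\times L^1_{\rm loc}$. Multiplying a potential by a constant of modulus $1$ multiplies $s$ by the same constant. So, if $u_0^\ep=p^\ep e^{iS/\ep}$ and $V=S'/2$, then (\ref{dF}) gives
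\begin{equation}\label{blowup}
H^\ep(0,y,\la)=y\Im\la-\Re\int_0^y\overline{p^\ep(x)}\;\mathfrak s\big(p^\ep(x+\ep\,\cdot),V(x+\ep\,\cdot)\big)\,dx .
\end{equation}
By Proposition \ref{compact}, the profile is the limit of this expression, whenever the limit exists.

We use the following remark. Let $X^\ep,Y^\ep$ be measurable maps from a bounded interval to $L^1_{\rm loc}\times L^1_{\rm loc}$, whose distance tends to $0$ in measure. Assume that $Y^\ep$ is tight, meaning that outside a set of arbitrarily small measure it takes its values in a compact set independent of $\ep$. Then $\mathfrak s(X^\ep)-\mathfrak s(Y^\ep)\to0$ boundedly and in measure.

For (1) we take $S=0$. By Fubini's theorem, the distance between $u_0^\ep(x+\ep\,\cdot)$ and $\tilde u_0^\ep(x+\ep\,\cdot)$ tends to $0$ in measure. By (\ref{bounds}), the norm of $u_0^\ep(x+\ep\,\cdot)$ in $H^1(e^{-|z|}dz)$ is bounded in $L^2_{\rm loc}(dx)$, which gives tightness. The remark and (\ref{blowup}) show that $H^\ep(0,y,\la)-\tilde H^\ep(0,y,\la)\to0$. Hence every subsequence has a further subsequence along which the two families have a common profile. Theorem \ref{main} then gives (1).

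For (2) we take
\[
X^\ep(x)=\big(p^\ep(x+\ep\,\cdot),V(x+\ep\,\cdot)\big),\qquad Y^\ep(x)=\big(a(x)+b(x)\xi(x/\ep+\cdot),\,V(x)\big).
\]
Their distance tends to $0$ in measure, by the continuity of translations in $L^1_{\rm loc}$. The paths of $\xi$ lie in a translation invariant set $\Omega$ which is compact for locally uniform convergence, so $Y^\ep$ is tight. Therefore
\[
H^\ep(0,y,\la)=\int_0^yf\big(a(x),b(x),V(x),\xi(x/\ep+\cdot)\big)\,dx+o(1),
\]
where
\[
f(a,b,V,\xi)=\Im\la-\Re\big(\overline{a+b\xi(0)}\;\mathfrak s(a+b\xi,V)\big).
\]
The function $f$ is continuous on $\C^2\times\R\times\Omega$, and $|f|\le\Im\la+C(|a|+|b|)$. By Birkhoff's theorem, almost surely and for every interval, the averages of $\phi(\xi(x/\ep+\cdot))$ converge to $\mathbb E\phi(\xi)$ for all $\phi\in C(\Omega)$. Approximating $a,b,V$ by step functions, we may therefore replace $f$ by its expectation in the limit. For constant $a,b,V$, this expectation is the rate of decay of $\psi^+$, which is the Lyapunov exponent by the proof of Lemma \ref{hyperbolic}. A constant $V$ amounts to shifting $\la$ by $V$, so the expectation is $\gamma_{a,b}(\la+V)$. This proves the formula for $H_0$. Under (P) the same argument applies for $|y|\le\frac12$, and the function $\bar us$ in (\ref{dF}) is $1$-periodic.

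Finally $\gamma_{a,0}(\la)=|\Im\sqrt{\la^2-|a|^2}|$, because the eigenvalues of $A$ for the constant potential $a$ are $\pm i\sqrt{\la^2-|a|^2}$. Its boundary values and its Laplacian give the formulas stated after the corollary. \qed

\end{document}
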